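# Screening for all Riesz kernels: the second-order energy of the sphere and the thermodynamic limit of jellium

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$ and $-2<s<d$ we prove that the optimal Riesz $s$-energy of $N$ points on $\mathbb S^d$ has a second-order term with a limiting coefficient, as conjectured by Brauchart, Hardin and Saff. We also prove that Riesz jellium has a thermodynamic limit in this range, as conjectured by Lewin, Lieb and Seiringer. The limit exists at every temperature and equals that of the uniform electron gas. Both results follow from one theorem about bounded measurable densities on $C^1$ manifolds. The main step replaces electrostatic screening, which needs $s\ge d-2$, by the spectral mechanism behind Stein's screening effect in kriging.

## 1. Introduction

### 1.1 Two conjectures and what was known

**The sphere.** Let $\mathcal E_s(N)$ be the minimum (for $s>0$) or maximum (for $s<0$) of $\sum_{i\ne j}|x_i-x_j|^{-s}$ over $N$ points of $\mathbb S^d$. Let $\mathcal E_{\log}(N)$ be the minimum of $-\sum_{i\ne j}\log|x_i-x_j|$. Write $V_s$ and $V_{\log}$ for the energies of normalized surface measure. The case $d=2$, $s=1$ is Thomson's problem, and $s=-1$ is the problem of the maximal sum of distances.

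For $-2<s<d$, $s\neq 0$, the difference $\mathcal E_s(N)-V_sN^2$ lies between two negative multiples of $N^{1+s/d}$. This is due to Alexander, Stolarsky, Beck, Wagner, Rakhmanov–Saff–Zhou, Kuijlaars–Saff and Brauchart; see the survey [BHS]. Conjecture 3 of [BHS], which for $d=2$ and $0<s<2$ appears in [KS], asserts that the ratio converges. The same paper asks for the logarithmic analogue and predicts the constants in special dimensions.

Bétermin and Sandier [BS] proved the existence of the constant for the logarithmic energy on $\mathbb S^2$. Its value follows from recent work on the triangular lattice [O, R]. Hardin, Saff, Simanek and Su [HSSS] treated periodic kernels on flat tori for $0\le s<d$.

**Jellium.** The thermodynamic limit of Coulomb jellium is due to Lieb and Narnhofer [LN]. For $\max(0,d-2)\le s<d$, Petrache and Serfaty [PS1] obtained the next-order ground state energy in $\mathbb R^d$, extending work of Sandier–Serfaty and Rougerie–Serfaty. Leblé and Serfaty [LS] obtained the free energy. These proofs represent the kernel through a second-order elliptic equation, which is unavailable for $s<d-2$. Lewin, Lieb and Seiringer [LLS2] conjectured that the thermodynamic limit exists for all $-2\le s<d$.

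For the uniform electron gas, in which the one-particle density is prescribed, the ground state limit is known for $0<s<d$ [CP1, LLS1]. It is known to equal the jellium limit when also $s\ge d-2$ [CP2, LLS2]. Its logarithmic version is conjectured in [CP2].

### 1.2 Results

Throughout, $d\ge1$ and $-\min(2,d)<s<d$. Put
$$g(x)=|x|^{-s}/s\quad(s\ne0),\qquad g(x)=-\log|x|\quad(s=0).$$
For $X=\sum_{i=1}^n\delta_{x_i}$ and a measure $m$ of mass $n$, let
$$F(X,m)=\sum_{i\ne j}g(x_i-x_j)-2\iint g(x-y)\,X(dx)\,m(dy)+\iint g(x-y)\,m(dx)\,m(dy).$$

Let $M\subset\mathbb R^p$ be an embedded $d$-dimensional $C^1$ submanifold without boundary, with surface measure $\mathrm{vol}$. The case $M=\mathbb R^d$ is allowed. Let $\mu=\rho\,\mathrm{vol}$ be a probability measure, where $\rho$ is bounded, measurable, and zero outside a compact subset of $M$.

For $\mathbf x\in M^N$ let $X_N=\sum_i\delta_{N^{1/d}x_i}$, and let $m_N$ be the image of $N\mu$ under dilation by $N^{1/d}$. Set
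$$H_N(\mathbf x)=F(X_N,m_N)=N^{-s/d}F\Big(\sum_i\delta_{x_i},N\mu\Big)+\mathbf 1_{s=0}\frac{N\log N}{d}.$$
For a temperature $\tau\ge0$ define
$$\Phi_N=\inf_P\Big\{\int H_N\,dP+\tau\operatorname{Ent}(P\,|\,\mu^{\otimes N})\Big\}.$$
Here $P$ ranges over probability measures on $M^N$, $\operatorname{Ent}$ is relative entropy, and $0\cdot\infty=0$. Thus $\Phi_N=\inf H_N$ if $\tau=0$, and $\Phi_N=-\tau\log\int e^{-H_N/\tau}d\mu^{\otimes N}$ if $\tau>0$. Let $\Phi_N^*\ge\Phi_N$ be the same infimum over symmetric $P$ whose one-point marginals equal $\mu$.

**Theorem 1.** *There is a function $e:[0,\infty)\to\mathbb R$, depending only on $s$ and $d$, such that for all $M,\mu,\tau$ as above,*
$$\lim_{N\to\infty}\frac{\Phi_N}N=\lim_{N\to\infty}\frac{\Phi^*_N}N=\int_M\varphi_\tau(\rho)\,d\mathrm{vol},$$
*where $\varphi_\tau(0)=0$ and*
$$\varphi_\tau(\lambda)=\lambda^{1+s/d}\,e(\tau\lambda^{-s/d})-\mathbf 1_{s=0}\frac{\lambda\log\lambda}{d}.\tag{1}$$

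A variational formula for $e$ is given in Section 2.3.

**Corollary 2 (spheres).** *Let $d\ge2$ and $-2<s<d$. For $s\ne0$, with $C_{s,d}=s\,e(0)$,*
$$\mathcal E_s(N)=V_sN^2+C_{s,d}\,|\mathbb S^d|^{-s/d}N^{1+s/d}+o(N^{1+s/d}).$$
*For $s=0$,*
$$\mathcal E_{\log}(N)=V_{\log}N^2-\frac{N\log N}d+\Big(e(0)+\frac{\log|\mathbb S^d|}{d}\Big)N+o(N).$$

By Stolarsky's invariance principle [Sto], the case $s=-1$ shows that $N^{(d+1)/(2d)}$ times the optimal $L^2$ spherical cap discrepancy converges.

**Corollary 3 (the constant).** *Let $d=2,8$ or $24$, and let $\Lambda$ be the triangular, $E_8$ or Leech lattice of covolume one. Let $\zeta_\Lambda(s)$ be the analytic continuation of $\sum_{x\in\Lambda\setminus0}|x|^{-s}$. Then $C_{s,d}=\zeta_\Lambda(s)$ for $s\neq0$, and $e(0)=\zeta'_\Lambda(0)$ for $s=0$.*

This corollary uses the universal optimality theorems of [CKMRV] for $d=8,24$ and of the 2026 preprint [O] for $d=2$. Nothing else in the paper depends on them. For Thomson's problem it gives
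$$\mathcal E_1(N)=N^2-(1.1061\ldots)N^{3/2}+o(N^{3/2}).$$

**Corollary 4 (jellium).** *Let $\Omega\subset\mathbb R^d$ be bounded and measurable with volume one, and let $\Omega_N=N^{1/d}\Omega$. Then $N^{-1}\inf_X F(X,\mathbf 1_{\Omega_N}dx)\to e(0)$. For $\tau>0$,*
$$-\frac{\tau}{N}\log\Big(\frac1{N!}\int_{\Omega_N^N}e^{-F(X,\mathbf 1_{\Omega_N}dx)/\tau}\,dx_1\cdots dx_N\Big)\longrightarrow e(\tau)-\tau .$$
*The limits are unchanged if the one-particle density is constrained to be $\mathbf 1_{\Omega_N}$.*

**Corollary 5 (external fields).** *Let $V:M\to(-\infty,\infty]$ be Borel. Suppose that for some constant $c$ the function $\mathcal V=V+2g*\mu-c$ is nonnegative on $M$ and zero $\mu$-a.e. Put*
$$E_N=\sum_{i\ne j}g(x_i-x_j)+N\sum_iV(x_i),\qquad I_V=\iint g\,d\mu\,d\mu+\int V\,d\mu,$$
*and $a_N=N^{2-s/d}I_V-\mathbf 1_{s=0}(N\log N)/d$. Then*
$$N^{-s/d}\inf E_N=a_N+N\int\varphi_0(\rho)\,d\mathrm{vol}+o(N).$$
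*If $\tau>0$ and $e^{-\beta\mathcal V}$ is integrable for some $\beta>0$, then*
$$-\tau\log\int_{M^N}e^{-N^{-s/d}E_N/\tau}\,d\mathrm{vol}^{\otimes N}=a_N+N\int\big(\varphi_\tau(\rho)+\tau\rho\log\rho\big)\,d\mathrm{vol}+o(N).$$

**What is new.** Corollary 2 proves the existence statement of the conjecture of [BHS] for all $-2<s<d$. Corollary 4 proves the conjecture of [LLS2], along dilates of any shape, for $d\ge2$ and $-2<s<d$. It also gives the free energy and the equality with the uniform electron gas. Corollary 5 extends the expansions of [PS1, LS] below $s=d-2$ and to manifolds, and it needs no regularity of $\rho$ or of its support. We obtain no rate of convergence.

The very recent preprint [A] also studies minimal energies on compact submanifolds for $-2<s<d$. I have not seen its full text, so I cannot exclude an overlap with the zero-temperature statements above. I know of no earlier result on the free energy limit for $s<d-2$.

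### 1.3 The method

Stein [St] explains why distant observations become irrelevant in kriging by two facts. First, a negligible fraction of the prediction error comes from any bounded range of frequencies. Second, the spectral density satisfies $f(\omega+v)/f(\omega)\to1$ as $|\omega|\to\infty$ for bounded $v$.

We apply this to integration error. Apart from self-energies, $F(X,m)$ is the variance of $\int Z\,d(X-m)$ for a random field $Z$ with spectral density proportional to $|\omega|^{s-d}$. Cut a configuration off by a smooth window of size $L$, and measure frequencies in units of $1/L$. The cutoff shifts frequencies by bounded amounts. This changes nothing at high frequencies, by Stein's second fact, and bounded frequencies carry a negligible part of the energy, as in his first. Hence the cutoff costs no energy in the limit (Lemma 8).

The cutoff leaves fractional charges, which we round by the pivotal method of survey sampling [DT, GLS]. We then assemble independent blocks, using the additivity of the indirect energy as in [LLS1]. The lower bound uses tagged stationary processes as in [LS], with an energy defined through two-point correlations as in [Le].

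## 2. Preliminaries

Constants $C$ may change from line to line. We use $\hat h(\xi)=\int h(x)e^{-2\pi ix\cdot\xi}dx$. Point configurations may have multiple points.

### 2.1 The kernel

Let $G_r(x)=e^{-\pi|x|^2/r^2}$, and let $\kappa(dr)=c_sr^{-s-1}dr$ with $c_s=\pi^{s/2}/\Gamma(1+s/2)$. Comparing radial derivatives gives
$$g=u+w,\qquad u=\int_0^1G_r\,\kappa(dr),\qquad w=b+\int_1^\infty(G_r-1)\,\kappa(dr),\tag{2}$$
where $b$ is a constant, equal to $c_s/s$ if $s\ne0$. The function $u\ge0$ is integrable on $\mathbb R^d$. The function $w$ is continuous, and $w(0)=b$.

For a finite signed measure $\nu$ on $\mathbb R^p$,
$$Q_r(\nu):=\iint G_r(x-y)\,\nu(dx)\nu(dy)=(2/r)^p\int_{\mathbb R^p}(G_r^2*\nu)(z)^2\,dz.\tag{3}$$
Since $m_N(B(z,r))\le Cr^d$ uniformly in $z$, $r$ and $N$, we have $G_r*m_N\le Cr^d$. Hence
$$H_N=\int_0^\infty\big(Q_r(X_N-m_N)-N\mathbf 1_{r\le1}\big)\kappa(dr)-bN,\tag{4}$$
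and the integrand is at least $-CNr^d\mathbf 1_{r\le1}$. In particular $H_N\ge-CN$.

Put $\alpha=d-s\in(0,d+2)$. For a compactly supported signed measure $\nu$ on $\mathbb R^d$ of total mass zero, define the Hilbert norm
$$\|\nu\|^2=\iint w(x-y)\,\nu(dx)\nu(dy)=\int|\hat\nu|^2f,$$
where
$$f(\xi)=\int_1^\infty\hat G_r(\xi)\,\kappa(dr)=c_s|\xi|^{-\alpha}\int_{|\xi|}^\infty t^{\alpha-1}e^{-\pi t^2}dt.$$
Let $f_*(\xi)=|\xi|^{-\alpha}(1+|\xi|)^{-d}$. Then $f\le Cf_*$ everywhere, and $f_*\le Cf$ on the unit ball.

Fix $\gamma$ with $\max(0,-s)<\gamma<\min(2,d)$. From $1-G_r(x)\le C(|x|/r)^\gamma$ we get
$$\|\delta_x-\delta_y\|^2\le C|x-y|^\gamma.\tag{5}$$

### 2.2 Finite point processes

Let $Y$ be a point process with finite mean measure $m_Y$. Write $\operatorname{Ent}(Y|m)$ for the relative entropy of its law with respect to the Poisson process of finite intensity measure $m$. Put $\operatorname{Ent}(Y)=\operatorname{Ent}(Y|m_Y)$. We use four standard facts.

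* **(E1)** The formula for the density of one Poisson law with respect to another gives
$$\operatorname{Ent}(Y|m)=\operatorname{Ent}(Y)+\int(t\log t-t+1)\,dm\ge\operatorname{Ent}(Y),\qquad t=dm_Y/dm.$$
The integral is read as $+\infty$ unless $m_Y\ll m$.
* **(E2)** $\operatorname{Ent}(Y)$ is invariant under Borel injections. It is subadditive under independent sums, by the data processing inequality.
* **(E3)** For disjoint sets $D_j$, $\sum_j\operatorname{Ent}(Y|_{D_j}\,|\,m|_{D_j})\le\operatorname{Ent}(Y|m)$, because the Poisson law is a product.
* **(E4)** If $Y$ consists of $N$ points with joint law $P$, and $\mu'$ is a probability measure, then
$$\operatorname{Ent}(Y|N\mu')\le\operatorname{Ent}(P|\mu'^{\otimes N})+\log(N!e^NN^{-N}),$$
with equality for symmetric $P$. The last term is positive and $O(\log N)$.

Call $Y$ *admissible* if it has a deterministic number of points $y_1,\dots,y_n$ in a fixed bounded set, and $m_Y(B(z,r))\le Cr^d$ for all $z,r$. Define
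$$I(Y)=\mathbb EF(Y,m_Y)=\mathbb E\sum_{i\ne j}g(y_i-y_j)-\iint g\,dm_Y\,dm_Y,\qquad J(Y)=I(Y)+\tau\operatorname{Ent}(Y).$$
For independent summands the cross terms in $I$ cancel. Hence
$$J(Y_1+Y_2)\le J(Y_1)+J(Y_2)\qquad\text{for independent admissible }Y_1,Y_2.\tag{6}$$

The next lemma is a form of stratified sampling.

**Lemma 6.** *If $0\le\tilde m\le m_N$ has integer mass $k\ge1$, there is an admissible $Z$ with mean $\tilde m$ and*
$$J(Z)\le-k\,g\big(C(N/k)^{1/d}\big)+\tau k,$$
*where $g$ is viewed as a function of distance. In particular $J(Z)/N$ is bounded above by a function of $k/N$ that tends to zero with $k/N$.*

*Proof.* The support of $\mu$ is covered by finitely many Lipschitz images of a $d$-cube. Using Hilbert's space-filling curve and joining the pieces by segments, we cover it by a $1/d$-Hölder curve $[0,1]\to\mathbb R^p$. Dilate this curve by $N^{1/d}$, and lift $\tilde m$ to $[0,1]$ by taking smallest preimages.

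The lift has no atoms. Cut $[0,1]$ into $k$ intervals of mass one, with lengths $\ell_j$. This writes $\tilde m$ as a sum of probability measures $\tilde m_j$ carried by sets of diameter at most $C(N\ell_j)^{1/d}$.

Draw one point from each $\tilde m_j$, independently. Each one-point process has $\operatorname{Ent}=1$. Since $g$ is decreasing,
$$I(Z)=-\sum_j\iint g\,d\tilde m_j\,d\tilde m_j\le-\sum_jg\big(C(N\ell_j)^{1/d}\big).$$
The function $t\mapsto-g(t^{1/d})$ is concave because $s>-d$. Jensen's inequality finishes the proof. ∎

### 2.3 Stationary processes

Let $\Xi$ be a stationary point process on $\mathbb R^d$ of finite intensity $\lambda'$. For a background density $\lambda\ge0$, put
$$q(r)=(2/r)^d\,\mathbb E\Big(\int G_r^2\,d(\Xi-\lambda\,dx)\Big)^2\ \ge\ r^d(\lambda'-\lambda)^2.\tag{7}$$
The inequality is Jensen's.

Now let $\lambda'=\lambda$. If some $q(r)$ is finite, then $\Xi$ is locally square integrable. It then has a reduced second factorial moment measure $R\ge0$, defined by $\mathbb E\sum_{i\ne j}h(x_i,x_j)=\iint h(x,x+y)\,dx\,R(dy)$.

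The Fourier transform of $\lambda\delta_0+R-\lambda^2dx$ is a symmetric positive measure $S$, the Bartlett spectrum [DV, §8.2]. For Schwartz functions $h$,
$$\mathbb E\Big|\int h\,d(\Xi-\lambda\,dx)\Big|^2=\int|\hat h|^2dS,\qquad q(r)=\lambda+\int G_r\,dR-\lambda^2r^d=\int\hat G_r\,dS.\tag{8}$$
In particular $q$ is bounded on $(0,1]$, so $S(B(0,t))\le Ct^d$ for $t\ge1$.

Define the energy per unit volume by
$$W(\Xi)=\int_0^\infty\big(q(r)-\lambda\mathbf 1_{r\le1}\big)\kappa(dr)-b\lambda.$$
The integrand is at least $-\lambda^2r^d\mathbf 1_{r\le1}$, so $W\ge-C(\lambda+\lambda^2)$. If $\lambda=1$ and $W<\infty$, then (8) gives
$$W(\Xi)=\int u\,dR-\int u\,dx+\int f\,dS-b,\qquad S(\{0\})=0,\qquad\int f_*\,dS<\infty.\tag{9}$$

The specific entropy is $\operatorname{ent}(\Xi)=\lim\operatorname{Ent}(\Xi|_D)/|D|$, taken along the dilates $D$ of a parallelepiped. By (E3) and packing, the limit exists and equals the supremum over all parallelepipeds. So an invertible linear map divides $\operatorname{ent}$ by its Jacobian.

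Define
$$\varphi_\tau(\lambda)=\inf\{W(\Xi)+\tau\operatorname{ent}(\Xi):\ \Xi\text{ stationary of intensity }\lambda\},\qquad e(\tau)=\varphi_\tau(1).$$
Dilating a process of intensity one by $\lambda^{-1/d}$ replaces $q(r)$ by $\lambda q(\lambda^{1/d}r)$. It therefore replaces $W$ by $\lambda^{1+s/d}W-\mathbf 1_{s=0}\lambda(\log\lambda)/d$, and $\operatorname{ent}$ by $\lambda\operatorname{ent}$. This proves (1).

## 3. The lower bound

**Proposition 7.** *Let $\mu'=\rho'\mathrm{vol}$ be a probability measure on $M$, and let $P_N$ be probability measures on $M^N$. Then*
$$\liminf_N\frac1N\Big(\int H_N\,dP_N+\tau\operatorname{Ent}(P_N|\mu'^{\otimes N})\Big)\ge\int\varphi_\tau(\rho)\,d\mathrm{vol}+\tau\operatorname{Ent}(\mu|\mu').$$

*Proof.* We may assume that the left side is finite, and pass to a subsequence along which it is a limit. Write $\epsilon=N^{-1/d}$.

**Step 1: local limits.** Cover almost all of $M$ by countably many disjoint compact sets of positive measure, each contained in a graph chart. Call them patches.

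For a given patch there are orthonormal coordinates and an open set $O\times O'\subset\mathbb R^d\times\mathbb R^{p-d}$ in which $M$ is the image of a $C^1$ map $\Psi(v)=(v,\psi(v))$, $v\in O$. The patch is $\Psi(U)$ with $U\subset O$ compact. Let $\mathcal J$ be the Jacobian of $\Psi$. Put $\theta=(\rho\circ\Psi)\mathcal J$ and $\theta'=(\rho'\circ\Psi)\mathcal J$, extended by zero outside $O$.

Sample $\mathbf x$ from $P_N$. Let $\Psi(v_i)$ be those of its points that lie in $\Psi(O)$, and set
$$\Xi_N^v=\sum_i\delta_{(v_i-v)/\epsilon}.$$
Choose $v$ uniformly in $U$, independently of $\mathbf x$. Then
$$\mathbb E\,\Xi_N^v(B)\le|B|/|U|\quad\text{for every Borel set }B.\tag{10}$$
So the pairs $(v,\Xi_N^v)$ are tight for the vague topology. Along a diagonal subsequence they converge in law, for every patch, to a pair $(v,\Xi)$ that also satisfies (10).

Translating $\Xi_N^v$ by a fixed vector amounts to shifting $v$ by $O(\epsilon)$. This changes the law of $v$ by $o(1)$ in total variation. Hence the limit law is invariant under translations of $\Xi$. For a.e. $v$, the conditional law of $\Xi$ given $v$ is therefore that of a stationary process $\Xi^v$ of finite intensity.

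For $x=\Psi(v)$, let $\Xi_x=D\Psi(v)\Xi^v$. This is a stationary process on the tangent plane $T_xM\cong\mathbb R^d$. Let $q_x$ be its function (7) with background $\rho(x)$.

**Step 2: energy.** Fix $r>0$. In (3) use the coordinates $z=\Psi(v)/\epsilon+(0,t)$ with $v\in U$ and $t\in\mathbb R^{p-d}$, so that $dz=N\,dv\,dt$. For fixed $t$, mass outside the chart contributes $O(Ne^{-c/\epsilon^2})$ to $G_r^2*(X_N-m_N)(z)$. The remaining part is
$$\int G_r^2\Big(\frac{\Psi(v+\epsilon y)-\Psi(v)}\epsilon-(0,t)\Big)\big(\Xi_N^v(dy)-\theta(v+\epsilon y)\,dy\big).$$
The integrand converges locally uniformly and is at most $G_r^2(y)$. Its tails are thus controlled by (10). Also $\theta(\cdot+\epsilon y)\to\theta$ in $L^1$. So this random variable converges in law to
$$\int G_r^2\big(D\Psi(v)y-(0,t)\big)\big(\Xi(dy)-\theta(v)\,dy\big).$$

Let $t^\perp$ be the component of $(0,t)$ normal to $T_xM$. By stationarity, the second moment of the last expression, given $v$, is $G_r^4(t^\perp)(r/2)^dq_x(r)$. The map $(y,t)\mapsto D\Psi(v)y+(0,t)$ has determinant one, so $t\mapsto t^\perp$ has Jacobian $1/\mathcal J(v)$. Therefore
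$$\int G_r^4(t^\perp)\,dt=\mathcal J(v)(r/2)^{p-d}.$$

Restrict (3) to finitely many patches and to $|t|\le T$. The corresponding regions are disjoint for large $N$. Apply Fatou's lemma, and then let $T$ and the number of patches increase. We get
$$\liminf_NN^{-1}\mathbb E\,Q_r(X_N-m_N)\ge\int_Mq_x(r)\,d\mathrm{vol}(x).$$
By (4) and Fatou's lemma in $r$,
$$\liminf_NN^{-1}\mathbb EH_N\ge\int_0^\infty\Big(\int_Mq_x(r)\,d\mathrm{vol}-\mathbf 1_{r\le1}\Big)\kappa(dr)-b.$$

The left side is finite, so $\int_1^\infty q_x\,d\kappa<\infty$ for a.e. $x$. By (7) and $s<d$, the process $\Xi_x$ has intensity $\rho(x)$. The bound $q_x(r)-\rho(x)\ge-\rho(x)^2r^d$ now justifies exchanging the integrals:
$$\liminf_NN^{-1}\mathbb EH_N\ge\int_MW(\Xi_x)\,d\mathrm{vol}(x).\tag{11}$$

**Step 3: entropy.** Let $D=[0,L)^d$, and take finitely many patches. For $v_0\in\epsilon D$ and large $N$, the sets $\Psi(v+\epsilon D)$ with $v\in U\cap(v_0+\epsilon L\mathbb Z^d)$ are disjoint, also across patches. Apply (E3) and (E4), and integrate over $v_0$:
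$$\sum_{\text{patches}}\int_U\operatorname{Ent}\big(\Xi_N^v|_D\,\big|\,\theta'(v+\epsilon y)\mathbf 1_Ddy\big)\,dv\le\frac{L^d}N\Big(\operatorname{Ent}(P_N|\mu'^{\otimes N})+O(\log N)\Big).$$

Each summand is $|U|$ times the relative entropy of two laws of pairs consisting of $v$ and a configuration in $D$. The first law converges weakly, because $\Xi$ a.s. has no point on $\partial D$. The second converges in total variation. Relative entropy is jointly lower semicontinuous. Since $\Xi^v$ has intensity $\theta(v)$, (E1) gives
$$\sum_{\text{patches}}\int_U\Big(\frac{\operatorname{Ent}(\Xi^v|_D)}{L^d}+\theta\log\frac\theta{\theta'}-\theta+\theta'\Big)dv\le\liminf_N\frac{\operatorname{Ent}(P_N|\mu'^{\otimes N})}N.$$
The integrands are nonnegative. Let $L\to\infty$, using Fatou's lemma, and include all patches. The left side becomes $\int_M\operatorname{ent}(\Xi_x)\,d\mathrm{vol}+\operatorname{Ent}(\mu|\mu')$. Multiply by $\tau$ and add (11). ∎

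Apply Proposition 7 and Lemma 6, with $k=N$, to the uniform measure on a unit cube. This gives $-C\le e(\tau)\le C+\tau$. As an infimum of affine functions, $e$ is concave and hence continuous on $(0,\infty)$. By (1), **$\varphi_\tau$ is finite and continuous on $[0,\infty)$** for each $\tau\ge0$.

## 4. The screening lemma

Let $\Xi$ be stationary of intensity one, with $W(\Xi)<\infty$. Let $\chi\in C_c^\infty((0,1)^d)$ satisfy $0\le\chi\le1$ and $\bar\chi:=\int\chi>0$. For $L\ge1$ put
$$\chi_L=\chi(\cdot/L),\qquad T_L=\int\chi_L\,d\Xi,\qquad\sigma_L=\chi_L\Xi-\frac{T_L}{\bar\chi L^d}\,\chi_L\,dx.$$
The random measure $\sigma_L$ has total mass zero.

**Lemma 8.** *As $L\to\infty$, we have $T_L/L^d\to\bar\chi$ in $L^2$, and*
$$L^{-d}\,\mathbb E\|\sigma_L\|^2\longrightarrow\int\chi^2\,dx\int f\,dS.$$

*Proof.* By (8), the variance of $T_L/L^d$ is $\int|\hat\chi(L\omega)|^2S(d\omega)$. This tends to zero by dominated convergence, since $S(\{0\})=0$.

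Next,
$$\hat\sigma_L(\xi)=\int\chi_L(x)\Big(e^{-2\pi ix\cdot\xi}-\frac{\hat\chi(L\xi)}{\bar\chi}\Big)\big(\Xi(dx)-dx\big).$$
By (8) and Tonelli's theorem, $L^{-d}\mathbb E\|\sigma_L\|^2=\int A_L\,dS$, where
$$A_L(\omega)=\int f(\eta/L)\,|K(\eta,L\omega)|^2d\eta,\qquad K(\eta,\zeta)=\hat\chi(\eta-\zeta)-\frac{\hat\chi(\eta)\hat\chi(-\zeta)}{\bar\chi}.$$
Note that $K(0,\zeta)=0$. By (9) and dominated convergence, it suffices to prove for $\omega\neq0$ that
$$A_L(\omega)\le Cf_*(\omega),\qquad A_L(\omega)\to f(\omega)\int\chi^2.\tag{12}$$
Write $\zeta=L\omega$.

*Suppose $|\zeta|\le1$.* Then $|K(\eta,\zeta)|\le C\min(|\eta|,|\eta|^{-d})$ and $f(\eta/L)\le CL^\alpha|\eta|^{-\alpha}$. Since $0<\alpha<d+2$, we get $A_L(\omega)\le CL^\alpha\le Cf_*(\omega)$.

*Suppose $|\zeta|>1$.* On the ball $|\eta|<|\zeta|/2$, the rapid decay of $\hat\chi$ and $\nabla\hat\chi$ gives $|\nabla_\eta K|\le C|\zeta|^{-d-2}$. Hence $|K|\le C|\eta||\zeta|^{-d-2}$ there. This ball contributes at most
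$$CL^\alpha|\zeta|^{d+2-\alpha}|\zeta|^{-2d-4}=C|\omega|^{-\alpha}|\zeta|^{-d-2}\le Cf_*(\omega)|\zeta|^{-2}.\tag{13}$$
On its complement, $f(\eta/L)\le Cf_*(\omega)$, and $\int|K|^2d\eta\le C$. This proves the bound in (12).

Now fix $\omega\ne0$ and let $L\to\infty$. The contribution (13) vanishes. The second term of $K(\cdot,\zeta)$ tends to zero in $L^2$, so it can be dropped on the complement. What remains is
$$\int_{|v+L\omega|\ge L|\omega|/2}f(\omega+v/L)\,|\hat\chi(v)|^2dv.$$
This tends to $f(\omega)\int\chi^2$ by dominated convergence and Plancherel's theorem. ∎

## 5. Finite blocks

**Lemma 9 (rounding).** *Let $y_1,\dots,y_k\in[0,L]^d$ carry weights $a_i\in[0,1]$ with integer sum $n$. There are random $B_i\in\{0,1\}$ with $\mathbb EB_i=a_i$, $\sum B_i=n$, and*
$$\mathbb E\Big\|\sum_i(B_i-a_i)\delta_{y_i}\Big\|^2\le CL^\gamma(k-n)^{1-\gamma/d}.$$

*Proof.* We may assume $k>n$. Suppose that $\ell>0$ of the current weights lie in $(0,1)$. Then $\ell\ge2$, because the sum is an integer. Choose a closest pair $y_i,y_j$ among the corresponding points, breaking ties by index. By pigeonholing, $|y_i-y_j|\le CL\ell^{-1/d}$.

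Replace the current weights $(a_i,a_j)$ by $(a_i+t_\ell,a_j-t_\ell)$. Here $t_\ell$ has conditional mean zero and takes the two values $\min(1-a_i,a_j)$ and $-\min(a_i,1-a_j)$. At least one weight becomes $0$ or $1$. Repeat until all weights are integers, and call them $B_i$.

Each value of $\ell$ occurs at most once. Set $t_\ell=0$ if it does not occur, and put $v_\ell=\mathbb Et_\ell^2\le1$. The weights form a martingale, so orthogonality of increments gives
$$2\sum_\ell v_\ell=\sum_i\operatorname{Var}B_i=\sum_ia_i(1-a_i)\le k-n,$$
where $a_i$ are the original weights. Orthogonality in the norm $\|\cdot\|$, together with (5), bounds the required expectation by $CL^\gamma\sum_\ell v_\ell\ell^{-\gamma/d}$. Splitting at $\ell=k-n$, the last sum is at most
$$\sum_{\ell\le k-n}\ell^{-\gamma/d}+(k-n)^{-\gamma/d}\sum_\ell v_\ell\le C(k-n)^{1-\gamma/d}.\qquad∎$$

**Proposition 10.** *Let $\lambda>0$ and $\varepsilon>0$. There are a cube $D\subset\mathbb R^d$, a number $\lambda'<\lambda$, and an admissible process $Y$ of $n$ points in $D$, such that*
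$$n\ge(1-\varepsilon)\lambda|D|,\qquad m_Y\le\lambda'dx,\qquad J(Y)\le(\varphi_\tau(\lambda)+\varepsilon\lambda)|D|.$$

*Proof.* It suffices to construct, for every $\tau\ge0$ and $\varepsilon'>0$, a block with
$$n\ge(1-\varepsilon')|D|,\qquad m_Y\le(1+\varepsilon')dx,\qquad J(Y)\le(e(\tau)+\varepsilon')|D|.\tag{14}$$
Indeed, dilation by $t$ preserves $\operatorname{Ent}$ and changes $I$ to $t^{-s}I+\mathbf 1_{s=0}\,n\log t$. Take $\lambda_0$ slightly below $\lambda$, use (14) at temperature $\tau\lambda_0^{-s/d}$ with small $\varepsilon'$, and dilate by $\lambda_0^{-1/d}$. The proposition then follows from (1) and the continuity of $\varphi_\tau$.

**Construction.** Choose $\Xi$ of intensity one with $W(\Xi)+\tau\operatorname{ent}(\Xi)<e(\tau)+\varepsilon'/2$. Fix a small $\delta>0$, and take $\chi$ as in Section 4 with $\bar\chi\ge1-\delta$. Put
$$D=[0,L]^d,\qquad n=\lfloor(1-\delta)\bar\chi L^d\rfloor,\qquad \mathcal G=\{T_L\ge n\}.$$
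By Lemma 8, $p_L:=\mathbb P(\mathcal G)\to1$.

Condition on $\mathcal G$. Give each point $y$ of $\Xi$ in $D$ the weight $(n/T_L)\chi_L(y)\in[0,1]$. These weights sum to $n$. Order the points lexicographically and round the weights by Lemma 9. Let $Y$ be the resulting process of $n$ points. Then $m_Y\le p_L^{-1}\mathbf 1_Ddx$, and for large $L$,
$$n\ge(1-2\delta)L^d,\qquad\mathbb E[\Xi(D)-n\mid\mathcal G]\le3\delta L^d.\tag{15}$$
By (2),
$$I(Y)=\mathbb E\sum_{i\ne j}u(y_i-y_j)-\iint u\,dm_Y\,dm_Y+\mathbb E\|Y-m_Y\|^2-bn.\tag{16}$$

**Short range.** Since $Y\le\Xi|_D$ and $u\ge0$, the first term of (16) is at most $p_L^{-1}L^d\int u\,dR$.

Let $a:D\to[0,1]$ be the density of $p_Lm_Y$. Using $a(x)a(y)\ge a(x)+a(y)-1$, we get
$$\iint u\,dm_Y\,dm_Y\ge\iint_{D\times D}u(x-y)\,dx\,dy-2(L^d-p_Ln)\int u\ge L^d(1-4\delta-o(1))\int u.$$

**Long range.** Let $m_0=n\chi_L\,dx/(\bar\chi L^d)$, a deterministic measure of mass $n$. Then $\mathbb E\|Y-m_Y\|^2\le\mathbb E\|Y-m_0\|^2$.

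The measure $Y-m_0$ is the sum of $(n/T_L)\sigma_L$ and the rounding error, which has mean zero given $\Xi$. Lemmas 8 and 9, Jensen's inequality and (15) give
$$\mathbb E\|Y-m_0\|^2\le p_L^{-1}\mathbb E\|\sigma_L\|^2+CL^\gamma(3\delta L^d)^{1-\gamma/d}\le L^d\Big(\int f\,dS+C\delta^{1-\gamma/d}+o(1)\Big).$$
Comparing (16) with (9), we obtain
$$I(Y)\le L^d\big(W(\Xi)+C\delta^{1-\gamma/d}+o(1)\big),\tag{17}$$
where $C$ does not depend on $\delta$ or $\chi$.

**Entropy, when $\tau>0$.** Let $\Xi'$ be $\Xi|_D$ conditioned on $\mathcal G$. The event $\mathcal G$ depends only on $\Xi|_D$, and $t\log t\ge-1$. Hence
$$\operatorname{Ent}(\Xi'|\mathbf 1_Ddx)\le\frac{\operatorname{Ent}(\Xi|_D)+1}{p_L}-\log p_L=L^d(\operatorname{ent}(\Xi)+o(1)).$$

Let $h$ be the density of $\Xi'$ with respect to the unit Poisson process on $D$. Compare the pair $(Y,\Xi'-Y)$ with two independent Poisson processes on $D$ of intensities $1$ and $\delta$. Its density at a pair of configurations $(\mathbf y,\mathbf z)$ is
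$$h(\mathbf y+\mathbf z)\ \mathbb P(Y=\mathbf y\mid\Xi'=\mathbf y+\mathbf z)\ e^{\delta L^d}\delta^{-\#\mathbf z}.$$
The conditional probability is at most one. Take the expected logarithm and forget the second coordinate. By (E1) and (15),
$$\operatorname{Ent}(Y)\le\operatorname{Ent}(Y|\mathbf 1_Ddx)\le L^d\big(\operatorname{ent}(\Xi)+\delta+3\delta\log(1/\delta)+o(1)\big).\tag{18}$$

Choose $\delta$ small and then $L$ large. Then (15), (17), (18) and $m_Y\le p_L^{-1}dx$ give (14). ∎

## 6. The upper bound

Fix $\varepsilon\in(0,1/4)$. Let $x\in M$ be a Lebesgue point of $\rho$ with $\lambda=\rho(x)>0$; this holds for $\mu$-a.e. $x$. Since $\rho$ is bounded and $\varphi_\tau$ is continuous, $x$ is also a Lebesgue point of $\varphi_\tau(\rho)$. Take $D,\lambda',Y,n$ from Proposition 10, and fix $\lambda''\in(\lambda',\lambda)$.

**Step 1: perturbing one block.** For measurable $A\subset D$, let $Y_A$ be $Y$ conditioned to have all its points in $A$. We claim there is $\eta>0$ with the following property. If $|D\setminus A|\le\eta$, and $\Psi:D\to\mathbb R^p$ multiplies all distances by factors in $[1,1+\eta]$, then
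$$m_{Y_A}\le\lambda''\mathbf 1_A\,dy,\qquad J(\Psi Y_A)\le(\varphi_\tau(\lambda)+2\varepsilon\lambda)|D|.\tag{19}$$

The conditioning event has probability at least $1-\lambda\eta$. Hence $m_{Y_A}\le m_Y/(1-\lambda\eta)$, which gives the first bound for small $\eta$. As the two measures have equal mass, the bounded density of $m_{Y_A}$ tends in $L^1$ to that of $m_Y$ when $\eta\to0$.

The variable $\sum_{i\ne j}|g(y_i-y_j)|$ is integrable, since $I(Y)<\infty$ and $g$ is bounded below on bounded sets. Moreover
$$|g(\Psi y-\Psi y')-g(y-y')|\le C\eta\,(1+|g(y-y')|).$$
It follows that $I(\Psi Y_A)\to I(Y)$ as $\eta\to0$, uniformly in $A$ and $\Psi$.

If $\tau>0$, then $\operatorname{Ent}(Y)<\infty$, and dominated convergence gives $\operatorname{Ent}(\Psi Y_A)\le\operatorname{Ent}(Y_A|m_Y)\to\operatorname{Ent}(Y)$. This proves (19).

**Step 2: filling a small ball.** Near $x$, parametrize $M$ as a graph $\Psi$ over $T_xM$. Let $B$ be the closed ball in $\mathbb R^p$ with centre $x$ and radius $r$. There are balls $U_r\subset T_xM$ centred at the origin with $\Psi(U_r)\subset B$ and $|U_r|/\mathrm{vol}(B\cap M)\to1$ as $r\to0$.

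For small $r$, the map $\Psi$ multiplies distances in $U_r$ by factors in $[1,1+\eta]$. Its Jacobian is at least one. The set $A_r=\{v\in U_r:\rho(\Psi v)\ge\lambda''\}$ satisfies $|A_r|/|U_r|\to1$.

Dilate everything by $N^{1/d}$, and pack $N^{1/d}U_r$ with a grid of translates of $D$. Discard those cubes in which the complement of $N^{1/d}A_r$ has measure greater than $\eta$. At most $N|U_r\setminus A_r|/\eta$ cubes are discarded. So the number $k$ of remaining cubes satisfies
$$\frac{k|D|}{N\,\mathrm{vol}(B\cap M)}\to1\qquad\text{as }N\to\infty\text{ and then }r\to0.$$

In each remaining cube place an independent copy of $Y$, conditioned to lie in $N^{1/d}A_r$. Lift these copies to $N^{1/d}M$, and call their sum $X_B$. By (6) and (19), the mean of $X_B$ is at most $m_N|_{N^{1/d}B}$, and $J(X_B)\le k|D|(\varphi_\tau(\lambda)+2\varepsilon\lambda)$.

By the Lebesgue point property, for all small $r$ and all $N\ge N_0(x,r)$,
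$$\#X_B\ge(1-2\varepsilon)N\mu(B),\qquad J(X_B)\le N\int_{B\cap M}\varphi_\tau(\rho)\,d\mathrm{vol}+3\varepsilon N\mu(B).\tag{20}$$

**Step 3: covering.** By the Vitali–Besicovitch theorem, countably many disjoint balls of this kind cover $\mu$-almost all of $M$. The function $\varphi_\tau(\rho)$ is integrable and vanishes where $\rho=0$. So we can choose finitely many of the balls, with total $\mu$-measure at least $1-\varepsilon$, over which the integral of $\varphi_\tau(\rho)$ is within $\varepsilon$ of its integral over $M$.

Take the corresponding $X_B$ independent. The measure $\tilde m=m_N-\sum_Bm_{X_B}$ is nonnegative. Its mass is an integer, at most $3\varepsilon N$. Add an independent process $Z$ with mean $\tilde m$ from Lemma 6, with $Z$ empty if $\tilde m=0$.

The process $X=Z+\sum_BX_B$ has exactly $N$ points and mean exactly $m_N$. By (6), (20) and Lemma 6,
$$\limsup_N\frac{J(X)}N\le\int_M\varphi_\tau(\rho)\,d\mathrm{vol}+o_{\varepsilon\to0}(1).$$

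Order the points of $X$ uniformly at random and undo the dilation. The resulting law $P$ is symmetric and has marginals $\mu$. It satisfies $\int H_N\,dP=I(X)$, and $\operatorname{Ent}(P|\mu^{\otimes N})\le\operatorname{Ent}(X)$ by (E4). Thus $\Phi_N^*\le J(X)$.

Let $\varepsilon\to0$. Together with Proposition 7 for $\mu'=\mu$, this proves Theorem 1. ∎

## 7. Proofs of the corollaries

**Corollary 2.** Normalized surface measure $\mu$ has constant potential on $\mathbb S^d$. Hence
$$F\Big(\sum_i\delta_{x_i},N\mu\Big)=\sum_{i\ne j}g(x_i-x_j)-N^2\iint g\,d\mu\,d\mu.$$
Apply Theorem 1 with $\tau=0$ and $\rho=1/|\mathbb S^d|$. If $s\ne0$, multiply by $s$; for $s<0$ this turns the minimum into a maximum. ∎

**Corollary 3.** The passage from Gaussians to Riesz kernels follows the idea of [PS2]. We use the following theorem.

> For every $r>0$ there is a radial Schwartz function $h_r$ with $h_r\le G_r$, $\hat h_r\ge0$, and $\hat h_r(0)-h_r(0)=\sum_{x\in\Lambda\setminus0}G_r(x)$.

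For $d=8,24$ this is the construction behind the main theorem of [CKMRV]. For $d=2$ it is [O, Lemma 6.2 and (6.5)], as restated in [FP, §4].

Let $\Xi$ have intensity one and finite energy. Since $S\geq0$ is the Fourier transform of $\delta_0+R-dx$,
$$\int G_r\,dR\ge\int h_r\,dR=\int\hat h_r\,dS+\hat h_r(0)-h_r(0)\ge\sum_{x\in\Lambda\setminus0}G_r(x).$$
Put $\Theta(r)=\sum_{x\in\Lambda}G_r(x)$. By (8), $q(r)\ge\Theta(r)-r^d$ for all $r$, with equality for the uniformly translated lattice. So for $s\ne0$,
$$e(0)=c_s\Big[\int_0^1(\Theta(r)-1)\frac{dr}{r^{s+1}}+\int_1^\infty(\Theta(r)-r^d)\frac{dr}{r^{s+1}}+\frac1{s-d}-\frac1s\Big].$$

Both integrals are entire in $s$, the second by Poisson summation. For $s>d$ the right side equals $\int_0^\infty(\Theta-1)\,d\kappa=\zeta_\Lambda(s)/s$. Analytic continuation gives $e(0)=\zeta_\Lambda(s)/s$.

For the lattice, $W+b$ is continuous in $s$ at $0$. By (2), $b-1/s$ tends to the value of $b$ at $s=0$. So for $s=0$ we get $e(0)=\lim_{s\to0}(\zeta_\Lambda(s)+1)/s=\zeta_\Lambda'(0)$. ∎

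**Corollary 4.** Apply Theorem 1 with $M=\mathbb R^d$ and $\rho=\mathbf 1_\Omega$. The term $-\tau$ comes from $\log(N^N/N!)=N+o(N)$. The constrained problem is $\Phi_N^*$. ∎

**Corollary 5.** Expanding $F$ gives
$$N^{-s/d}E_N=a_N+H_N+N^{1-s/d}\sum_i\mathcal V(x_i).$$
The last term is nonnegative. It vanishes a.s. under every $P$ with marginals $\mu$. The first claim therefore follows from the two limits in Theorem 1.

For such $P$,
$$\operatorname{Ent}(P|\mathrm{vol}^{\otimes N})=\operatorname{Ent}(P|\mu^{\otimes N})+N\int\rho\log\rho\,d\mathrm{vol}.$$
The Gibbs variational principle and the limit of $\Phi_N^*/N$ give the upper bound in the second claim.

For the lower bound, let $z=\int e^{-\beta\mathcal V}d\mathrm{vol}$ and $\mu'=z^{-1}e^{-\beta\mathcal V}\mathrm{vol}$. For large $N$ we have $N^{1-s/d}/\tau\ge\beta$. The partition function is then at most
$$e^{-a_N/\tau}z^N\int e^{-H_N/\tau}\,d\mu'^{\otimes N}.$$
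Apply the Gibbs principle and Proposition 7, and use $\operatorname{Ent}(\mu|\mu')=\int\rho\log\rho\,d\mathrm{vol}+\log z$. ∎
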